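\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Cc}{\mathcal C}
\newcommand{\mf}{\mathfrak m}
\newcommand{\hf}{\mathfrak h}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hmeas}{\operatorname{hm}}

\title{Conformal invariance of double random currents:\\
the odd part and the XOR-Ising interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
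\maketitle

\begin{abstract}
Duminil-Copin, Lis and Qian proved that the clusters of the critical double random current on the square lattice have a conformally invariant scaling limit. We extend their theorem to the odd part of the current, that is, to the interfaces of the critical XOR-Ising model. For free and for wired currents in any Jordan domain, the whole nested family of interfaces converges, jointly with the height function, to an explicit family of level loops of the Gaussian free field. This proves a conjecture of Wilson on the square lattice. The main step is a height gap lemma, which we obtain by inserting typical pieces of interface near points sampled from harmonic measure.
\end{abstract}

\section{Introduction}

\subsection{Motivation and overview}

When the height function of a lattice model converges to the Gaussian free field (GFF), its level lines are expected to converge to SLE$_4$-type curves. Convergence of the field does not imply this, since a level line depends on individual heights and the limiting field only records averages. For the discrete GFF, Schramm and Sheffield \cite{SS09} bridged the two with their \emph{height gap lemma}, which says that the field has a constant effective value on each side of a level line. Miller \cite{Mil} extended this to Ginzburg--Landau models.

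The double random current carries an integer-valued height function. Duminil-Copin, Lis and Qian \cite{DLQ1,DLQ2} proved that at criticality this function converges to the GFF, and that the boundaries of the clusters converge to loops of two-valued sets of that field. Their work has since been developed in two directions. At the Ising point, the magnetisation field and the XOR-Ising field have been added to the coupling \cite{AHL,AS}; see also \cite{JSW}. Away from it, convergence is now available for the six-vertex height function \cite{DKLM,ADHLM1}, for the random-cluster model with $q=4$ \cite{ADHLM2}, and for the clusters of the critical Ashkin--Teller currents \cite{OAI}.

A current consists of its clusters together with its \emph{odd part}, the set of edges where its value is odd. The odd part is the set of domain walls of the XOR-Ising model, the product of two independent Ising models. It is also the set of discrete level lines of the height function \cite{Dub,BT}. In 2011, Wilson \cite{Wil} conjectured from simulations that these walls converge to level lines of the GFF, with heights spaced $\sqrt2$ times as far apart as for CLE$_4$. The convergence of clusters does not locate them. A limiting cluster has dimension $7/4$, and it contains level lines of a whole interval of heights. Wilson's statement is listed as a prediction in \cite{AHL}, and to our knowledge even the tightness of these curves was not known.

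In this paper we prove the conjecture on the square lattice. The argument has four steps.
\begin{itemize}
\item[(i)] We prove a crossing estimate that holds up to arbitrarily rough boundaries. We adapt the second moment method of Chelkak, Duminil-Copin and Hongler \cite{CDH} to the percolation studied by Alcalde L\'opez, Heeney and Lis \cite{AHL}.
\item[(ii)] We show that limits of discrete explorations are local sets of the GFF, although the boundary conditions they create are not solvable.
\item[(iii)] We prove a height gap lemma for one chordal interface, and identify its limit.
\item[(iv)] We transfer this to all loops, and identify them through the uniqueness of two-valued sets \cite{ASW}, as is done for clusters in \cite{DLQ1}.
\end{itemize}

\paragraph{Notation}
Let $D$ be a bounded Jordan domain. Let $D^\delta$ be the part of $\delta\Zb^2$ on or inside a simple lattice polygon that converges to $\partial D$. Curves are compared in the uniform distance up to reparametrisation. As in \cite{DLQ1}, two families of loops are $\ep$-close if the loops of diameter larger than $\ep$ in either family can be matched injectively to $\ep$-close loops of the other.

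For a domain $O$ we write $\hmeas_O$ for harmonic measure, $d_O$ for hyperbolic distance and $G_O$ for the Green's function, with $\Delta G_O(z,\cdot)=-\delta_z$. The GFF $\varphi$ in $D$ has covariance $G_D$. We set
\[
\lambda=\sqrt{\pi/8},\qquad a=\sqrt2\,\lambda,\qquad \beta=\tfrac12\log(1+\sqrt2).
\]
The two-valued set of $\varphi$ with boundary values $-p$ and $q$ is $\Ab_{-p,q}(\varphi)$, and $\Lc_{-p,q}(\varphi)$ is the family of loops bounding its complementary components. Inside such a loop $\ell$, the field is the sum of its boundary value and a zero-boundary GFF $\varphi^\ell$. The positive constants $c,C,\alpha$ may change from line to line.

\subsection{Convergence of the odd part of double random currents}

We consider the two critical double random currents of \cite{DLQ1}: the free current on $D^\delta$, and the wired current on its dual. The faces of the graph carrying the current are called \emph{cells}, and their centres are called \emph{sites}. The odd part of the current is the set of domain walls of $\tau=\sigma\sigma'$, where $\sigma,\sigma'$ are independent critical Ising models on the sites. The spins have \emph{plus} boundary conditions for the free current, and \emph{free} boundary conditions for the wired current.

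At a vertex with four odd edges, we join the north edge to the east edge and the south edge to the west edge. This splits the odd part into non-crossing curves, the \emph{interfaces}. Equivalently, we add the north-west to south-east diagonal to every square of sites, and define \emph{spin clusters} of $\tau$ in the resulting triangular lattice. Let $\Gamma^\delta$ be the family of outer boundaries of the spin clusters, omitting the cluster of the outer face in the plus case. Away from the boundary, these loops use every odd edge exactly once. The outermost loops form the first \emph{generation}, the outermost loops inside those form the second, and so on.

Let $h=h^\delta$ be twice the height function of \cite{DLQ1}, so that $ah^\delta\to\varphi$. It takes a constant value $k(\ell)$ along each $\ell\in\Gamma^\delta$. On the spin cluster just inside $\ell$ it equals $k(\ell)+s(\ell)$, where $s(\ell)=\pm1$.

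\begin{theorem}[Free currents; XOR-Ising model with plus boundary conditions]\label{thm:plus}
As $\delta\to0$, the triple $(ah^\delta,\Gamma^\delta,s)$ converges in law to $(\varphi,\Gamma,s)$, where $\varphi$ is a zero-boundary GFF in $D$ and $(\Gamma,s)$ is the following function of $\varphi$.
\begin{itemize}
\item The first generation is $\Lc_{-(1+\sqrt2)\lambda,(1+\sqrt2)\lambda}(\varphi)$.
\item The next generation inside a loop $\ell$ is $\Lc_{-2\lambda,2\sqrt2\lambda}(\varphi^\ell)$ if $s(\ell)=1$, and $\Lc_{-2\sqrt2\lambda,2\lambda}(\varphi^\ell)$ if $s(\ell)=-1$.
\item The boundary value of $\varphi$ inside $\ell$ is $ak(\ell)+\lambda s(\ell)$. In particular, $s(\ell)$ is the sign of the label of $\ell$ in its two-valued set.
\end{itemize}
\end{theorem}

\begin{theorem}[Wired currents; XOR-Ising model with free boundary conditions]\label{thm:free}
The same statement holds for the wired current, except that the first generation is $\Lc_{-\lambda,\lambda}(\varphi)$.
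\end{theorem}

These theorems have the following consequences.
\begin{itemize}
\item (Joint convergence) The limits are conformally invariant functions of $\varphi$. The two odd parts therefore converge jointly in the coupling of \cite{DLQ1}. They also converge jointly with the cluster boundaries, in the setting of \cite[Section~6]{DLQ1}.
\item (Dimension) By \cite{SSV}, $\Ab_{-p,q}$ has Hausdorff dimension $2-2\lambda^2/(p+q)^2$. The gasket of the outermost loops in Theorem~\ref{thm:plus} thus has dimension $\frac12+\sqrt2$.
\item (Nesting) By \cite[Proposition~20]{ASW}, the differences between the log conformal radii of successive loops around a point are independent copies of the exit time of Brownian motion from $[-\pi,\sqrt2\pi]$.
\end{itemize}
The last two items are the values that Wilson found numerically \cite[Table~I]{Wil}.

\begin{remark}
Our rule at vertices of degree four treats the two colours in the same way. This symmetry is used in Step~3 of the proof of Proposition~\ref{prop:gap}. We make no claim about rules that favour one colour, such as always keeping the plus spins connected.
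\end{remark}

\subsection{Convergence of a chordal interface and the height gap}

Take free boundary conditions for the spins, and fix distinct $x,y\in\partial D$. Colour the exterior of one boundary arc $+$ and the exterior of the other $-$, without changing the measure. Let $\gamma^\delta$ be the resulting interface from $x$ to $y$, with $+$ on its left.

\begin{theorem}\label{thm:chordal}
The pair $(ah^\delta,\gamma^\delta)$ converges in law to $\varphi$ together with its level line of height zero from $x$ to $y$, which is an $\mathrm{SLE}_4(-1;-1)$.
\end{theorem}

The height is $0$ on $\gamma^\delta$ and $\pm1$ next to it. The theorem says that the effective heights on its two sides are $\pm\lambda/a=\pm1/\sqrt2$. This value is produced by the microscopic shape of the curve. Indeed, Wilson observed numerically that such boundary conditions behave differently on a smooth boundary.

The strategy of proving a height gap and then applying a martingale characterisation is that of \cite{SS09}. Our proof of the gap does not construct the local picture at a typical point of the curve. The conditional mean of the field is a bounded harmonic function, so it is almost constant at small scales around a point sampled from harmonic measure. On the other hand, we can insert a typical piece of interface near that point, at any given scale and at bounded cost. The two facts are compatible only if the effective height is deterministic.

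\paragraph{Organization}
Section~\ref{sec:input} lists the results that we quote. Section~\ref{sec:discrete} contains the crossing estimates, and Section~\ref{sec:local} the local set property. We prove Theorem~\ref{thm:chordal} in Section~\ref{sec:gap}, and Theorems~\ref{thm:plus} and~\ref{thm:free} in Section~\ref{sec:loops}.

\section{Input from earlier work}\label{sec:input}

\paragraph{Results for double random currents}
A \emph{corner} $c=(v,u)$ of $D^\delta$ is a vertex $v$ together with an incident face $u$.

\begin{theorem}[{\cite[Sections~1--4]{DLQ1}}]\label{thm:DLQ}
The two currents can be coupled with a function $h$ on the vertices and faces of $D^\delta$, equal to zero on the outer face, so that the following holds.
\begin{itemize}
\item[(a)] For either current, $h$ is constant on each cluster $\Cc$, and $h(v)=h(\Cc)+\epsilon_\Cc\tau_v$ at each site $v$ adjacent to $\Cc$. Given the current and $\tau$, the $\epsilon_\Cc$ are independent uniform signs, except that $\epsilon_\Cc=1$ for the wired boundary cluster.
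\item[(b)] The restrictions of $ah$ to vertices and to faces converge to the same GFF $\varphi$, in law and in the sense of moments.
\item[(c)] For the free current in a disc, the outer boundaries of the outermost clusters converge to $\mathrm{CLE}_4$. In any $D$, the probability that a cluster of the free current joins a given compact set to the $\ep$-neighbourhood of $\partial D$ tends to $0$ as $\delta\to0$ and then $\ep\to0$.
\item[(d)] The function $h$ comes from the following dimer model. Each corner $c$ gives an edge $b_cw_c$ of weight $1$, called a road. The four corners along an edge of $D^\delta$ are joined by a quadrangle with weights $1/\sqrt2$. Each road is occupied with probability $1/2$, and its state determines $h(u)-h(v)=\pm1$ by a rule that does not depend on $c$. With $\omega=(1+i)/2$, a Kasteleyn matrix $K$ has entries $-1$ on roads, $\omega$ between corners sharing a vertex, and $\bar\omega$ between corners sharing a face.
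\end{itemize}
\end{theorem}

\paragraph{Results for the Ising model in rough domains}
Let $\Omega$ be a finite, connected and simply connected subgraph of $\Zb^2$. For boundary arcs $I,J$, let $\mathsf r(I,J)$ be the effective resistance between them. Let $Z(x,y)$ be the random walk partition function of \cite{CDH}, in which edges of $\Omega$ have conductance $1$ and the walk is killed through external edges of conductance $2(\sqrt2-1)$. Put $Z(I,J)=\sum_{x\in I,y\in J}Z(x,y)$. Brackets denote critical Ising correlations in $\Omega$ with free boundary conditions.

\begin{theorem}[\cite{CDH,Che}]\label{thm:CDH}
For $L>0$, the following holds with constants depending only on $L$.
\begin{itemize}
\item[(a)] Under any boundary conditions, the critical FK-Ising model connects $I$ to $J$ with probability at least $c$ if $\mathsf r(I,J)\le L$, and at most $1-c$ if $\mathsf r(I,J)\ge1/L$.
\item[(b)] For boundary vertices, $\langle\sigma_x\sigma_y\rangle^2\le CZ(x,y)$. If $\mathsf r(I,J)\le L$, then $\sum_{x\in I,y\in J}\langle\sigma_x\sigma_y\rangle^2\ge c$.
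\item[(c)] An upper bound on $\mathsf r(I,J)$ gives a lower bound on $Z(I,J)$, and conversely. If $I=[x,x']$, $J=[y,y']$ and $\zeta=Z(I,J)\le L$, then $\zeta\ge ce^{-C\mathsf r(I,J)}$ and
\[
Z(x,y)Z(x',y')\asymp Z(x,y')Z(x',y)\asymp\zeta^2Z(x,x')Z(y,y').
\]
\end{itemize}
\end{theorem}

Item (a) is \cite[Theorem~1.1]{CDH}. Item (b) consists of the two-point upper bound and the first moment bound in its proof \cite[Section~4]{CDH}. Item (c) is in \cite[Section~4 and Theorem~7.1]{Che}. We also use two facts from \cite[Section~6]{Che}. The resistances between the two pairs of opposite sides of a rectangle have bounded product. Resistance is comparable to extremal length, up to an additive constant.

\paragraph{Results in the continuum}
\begin{itemize}
\item[(C1)] \cite[Lemma~3.9]{SS13} Let $A$ be a random closed set. Suppose that for each open $U$, the event $A\cap U=\emptyset$ and the value of $A$ on this event are independent of the zero-boundary part of $\varphi$ in $U$, given the remaining part. Then $A$ is \emph{local}: $\varphi=\hf+\varphi^A$, where $\hf$ is harmonic off $A$ and, given $(A,\hf)$, the field $\varphi^A$ is a GFF in $D\setminus A$. The statement and its proof are unchanged if $A$ carries additional random marks.
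\item[(C2)] \cite{Sep,ASW} A local set with bounded harmonic function, and with upper Minkowski dimension less than $2$ on compact subsets of $D$, is \emph{thin}: the distribution $\hf$ is given by that function. If moreover $A\cup\partial D$ is connected and the function takes values in $\{-p,q\}$, then $A=\Ab_{-p,q}(\varphi)$, which is determined by $\varphi$.
\item[(C3)] \cite{KS} Consider a family of chordal lattice curves. Suppose that, at every stopping time, each conformal rectangle of large extremal length that has two opposite sides on the boundary of the slit domain, and does not separate the tip from the target, is crossed with probability at most $1/2$. Then the curves and their driving functions are jointly tight, and every limit is a Loewner curve with the limiting driving function.
\item[(C4)] \cite[Theorems~1.1--1.3 and~2.4]{MS}, \cite{WW} For a continuous Loewner curve with continuous driving function, let $g_t(z)$ be the harmonic measure from $z$ of the left side of $\gamma[0,t]$ minus that of its right side. If $g_t(z)$ is a martingale for every $z$, then $\gamma$ is an $\mathrm{SLE}_4(-1;-1)$. This curve is simple. It can be coupled with $\varphi$ as a thin local set with harmonic function $\lambda g_\infty$. It is then a function of $\varphi$, the level line of height zero.
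\end{itemize}

\section{Preliminaries on the discrete model}\label{sec:discrete}

\subsection{The dual percolation and its monotonicity}

The odd parts of the two summands of the current are the domain walls of $\sigma$ and $\sigma'$. An edge on which both summands are even carries no current with probability $1-e^{-4\beta}$. Let $\xi$ be the set of edges between sites that cross no current, and let $\xi^\pm$ be its part where $\tau=\pm$. Given $\tau$, the configuration $\sigma$ is an Ising model with coupling $2\beta$ on the edges where $\tau$ agrees and $0$ on the others, and $\xi$ is its FK representation. This is the percolation of \cite{AHL}, where FKG-type inequalities and crossing estimates are also obtained. We prove the versions that we need.

A \emph{state} prescribes $\tau$ on a set of \emph{revealed} sites, and possibly $\xi$ on edges between them. In the plus case, the outer face is a site revealed $+$. To \emph{wire} a set $+$ is to reveal it $+$ and declare it connected in $\xi$. Up to a global flip, this fixes $(\sigma,\sigma')=(+,+)$ on it. Wiring it $-$ fixes $(+,-)$.

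A \emph{piece} is a path $\pi$ that can occur in an interface with $+$ on its left, and $E_\pi$ is the event that it does. This event is a state: it prescribes $\tau$ at the vertices of the triangles crossed by $\pi$.

A boundary arc of a region, made of sides of cells, is \emph{favourable to} $+$ if no site of the region along it is revealed $-$, and each edge crossing it is either absent or has an endpoint revealed $+$. Each side of a revealed piece is favourable to its own colour. An unrevealed free boundary is favourable to both. All statements below also hold with the colours exchanged.

\begin{lemma}\label{lem:mono}
Replace the coupling $2\beta$ by $J_e^+\ge0$ where $\tau=+$ and by $J_e^-\ge0$ where $\tau=-$. In any state, the law of $(\tau,\xi^+,-\xi^-)$ is positively associated. It is increasing in $J^+$ and in the revealed spins, and decreasing in $J^-$.
\end{lemma}

\begin{proof}
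The weight of $\tau$ is $\mathcal Z_{J^+}(\{\tau=+\})\,\mathcal Z_{J^-}(\{\tau=-\})$, where $\mathcal Z_J(S)$ is the Ising partition function of the graph induced on $S$. For $v\notin S$,
\[
\mathcal Z_J(S\cup\{v\})/\mathcal Z_J(S)=2\Big\langle\cosh\sum_{u\in S}J_{uv}\sigma_u\Big\rangle_{S,J}.
\]
By the Griffiths inequalities this is increasing in $S$ and $J$. The theorems of Holley and FKG therefore apply to $\tau$. Given $\tau$, the configurations $\xi^\pm$ are independent FK-Ising models, each increasing in its graph and its couplings. A revealed edge amounts to a coupling $0$ or $\infty$.
\end{proof}

For free boundary conditions, the Edwards--Sokal coupling and colour symmetry give
\begin{equation}\label{eq:two}
\Pb[x\leftrightarrow y\text{ in }\xi^+]=\tfrac12\langle\sigma_x\sigma_y\rangle .
\end{equation}
Next take a discrete rectangle with free lateral sides and resistance $\mathsf r$ between its ends. The potential of the unit current changes by at most $1$ along each edge. Its level sets thus cut the rectangle into at least $c\mathsf r-C$ consecutive rectangles of resistance at least $1$, which we call \emph{blocks}. Let $\mathcal Z^{++}$ and $\mathcal Z^{+-}$ be the Ising partition functions with equal and with opposite spins on the ends. Their ratio is the probability that the FK-Ising model with the ends wired together has no crossing. With both ends wired $+$, the same coupling and Theorem~\ref{thm:CDH}(a) give
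\begin{equation}\label{eq:decay}
\Pb[\xi^+\text{ joins the ends}]=1-(\mathcal Z^{+-}/\mathcal Z^{++})^2\le Ce^{-\alpha\mathsf r}.
\end{equation}

\begin{lemma}\label{lem:mix}
\begin{itemize}
\item[(a)] Let $T$ separate two sets of sites $M$ and $M'$. Suppose that the FK-Ising model in $T$, wired on both sides, has no crossing with probability at least $p$. Then the laws of $(\sigma,\sigma',\xi)$ on $M$, given different spins on $M'$, have mutual densities at most $C(p)$.
\item[(b)] In any state, an unrevealed annulus of large enough aspect ratio contains a $\xi^+$-circuit around its hole with probability at least $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal Z(\mathbf s,\mathbf t)$ be the Ising partition function of $T$ with spins $\mathbf s,\mathbf t$ on its two sides. By FKG, the ratio $\mathcal Z(\mathbf s,\mathbf t)\mathcal Z(+,+)/(\mathcal Z(\mathbf s,+)\mathcal Z(+,\mathbf t))$ is decreasing in $\mathbf s$ and $\mathbf t$. It therefore lies in $[1,p^{-2}]$. Applying this to $\sigma$ and to $\sigma'$ proves (a).

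The outer boundary of a cluster of the free current is a $\xi$-circuit. By Theorem~\ref{thm:DLQ}(c), with probability at least $c$ there is one in a fixed annulus inside the disc. Now use (a) to pass to free boundary conditions, colour symmetry to choose the colour, and (a) again to pass to any state.
\end{proof}

\subsection{A crossing estimate up to rough boundaries}

Let $Q$ be a conformal rectangle whose \emph{lateral sides} are made of sides of cells, and whose two \emph{ends} have diameter at least $\delta/10$. A $\xi^+$-\emph{crosscut} of $Q$ is a $\xi^+$-path in $Q$, possibly a single plus site, between cells adjacent to the two lateral sides. It blocks all minus paths and all interfaces from one end to the other.

\begin{proposition}\label{prop:cross}
Let $L$ be the extremal distance between the ends of $Q$. Consider a state in which the lateral sides are favourable to $+$, and only plus spins are revealed in the cells of $Q$ that do not meet its ends. Then $Q$ has a $\xi^+$-crosscut with probability at least $1-Ce^{-\alpha L}$.
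\end{proposition}

\begin{proof}
\emph{Step 1.} We first show that in a discrete domain with free boundary conditions,
\begin{equation}\label{eq:freecross}
\mathsf r(I,J)\le C\quad\Longrightarrow\quad\Pb[I\leftrightarrow J\text{ in }\xi^+]\ge c .
\end{equation}
We may assume that $I$ and $J$ are disjoint. Since $Z(x,J)\le C$ for each $x$, we may also shorten $I$ so that $Z(I,J)\asymp1$. The resistance stays bounded by Theorem~\ref{thm:CDH}(c). Following \cite{CDH}, set
\[
N=\sum_{x\in I,\,y\in J}\langle\sigma_x\sigma_y\rangle\,\mathbf 1\{x\leftrightarrow y\text{ in }\xi^+\}.
\]
Then $\Eb N\ge c$ by \eqref{eq:two} and Theorem~\ref{thm:CDH}(b).

Fix $x,x'\in I$ and $y,y'\in J$. Let $\mathsf r$ be the resistance and $\zeta$ the partition function between $[x,x']$ and $[y,y']$. We claim that
\begin{equation}\label{eq:four}
\Pb[x\leftrightarrow y,\ x'\leftrightarrow y'\text{ in }\xi^+]\le C\zeta^\alpha\sqrt{Z(x,x')Z(y,y')}.
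\end{equation}
If $\mathsf r$ is bounded, then $\zeta\asymp1$. The left side is at most $\langle\sigma_x\sigma_{x'}\sigma_y\sigma_{y'}\rangle$, and the Lebowitz inequality with Theorem~\ref{thm:CDH}(b,c) gives the claim.

Otherwise, cut the domain at the potentials $\mathsf r/3$ and $2\mathsf r/3$, and wire both cuts $+$. This increases $\xi^+$ and makes the three parts independent. The middle part must be crossed, which has probability at most $Ce^{-\alpha\mathsf r}$ by \eqref{eq:decay}. In the first part, both $x$ and $x'$ must reach the cut. This has probability at most $\langle\sigma_x\sigma_{x'}\rangle^+$, the correlation with plus spins on the cut. By Theorem~\ref{thm:CDH}(a), the free FK-Ising model has an open path separating $[x,x']$ from the cut with probability at least $c$. Conditioning on the path nearest to the cut and comparing boundary conditions gives
\[
\langle\sigma_x\sigma_{x'}\rangle^+\le C\langle\sigma_x\sigma_{x'}\rangle\le C\sqrt{Z(x,x')}.
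\]
The third part is treated in the same way. Since $\zeta\ge ce^{-C\mathsf r}$, this proves \eqref{eq:four}.

Put $p_x=Z(x,J)$ and $q_y=Z(I,y)$, and write $p[x,x']$ and $q[y,y']$ for their sums over arcs. Theorem~\ref{thm:CDH}(c) gives $Z(x,y)\asymp p_xq_y$, so $\zeta\asymp p[x,x']\,q[y,y']$. Taking $\alpha<1$, we obtain
\[
\Eb N^2\le C\sum Z(x,y)Z(x',y')\zeta^{\alpha-1}
\le C\sum_{x,x'}p_xp_{x'}\,p[x,x']^{\alpha-1}\sum_{y,y'}q_yq_{y'}\,q[y,y']^{\alpha-1}\le C,
\]
because $t^{\alpha-1}$ is integrable at $0$. The Cauchy--Schwarz inequality yields \eqref{eq:freecross}.

\emph{Step 2.} Cut $Q$ into at least $cL-C$ blocks, and consider $2n+3$ consecutive blocks with free boundary conditions. By \eqref{eq:freecross}, the lateral sides of the central block are joined in $\xi^+$ with probability at least $c_0$, independent of $n$. By \eqref{eq:decay}, we can fix $n$ so that $\xi^+$ joins the central block to an extreme block with probability at most $c_0/2$. So the inner $2n+1$ blocks contain a crosscut with probability at least $c_0/2$.

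Apply Lemma~\ref{lem:mix}(a), with $T$ the two extreme blocks. The last probability is still at least $c$ when both ends are wired $-$. By Lemma~\ref{lem:mono}, free lateral sides and ends wired $-$ are the worst case among the states allowed, whatever is revealed in the other blocks. Using disjoint groups of blocks in turn finishes the proof.
\end{proof}

\subsection{Guiding and counting interfaces}

Consider a simply or doubly connected domain bounded by sides of cells, with revealed sites only along its boundary. Map it conformally to the unit disc $\Ub$ or to a round annulus of bounded modulus. A \emph{tube} of width $t$ is the $t$-neighbourhood of a curve between two boundary points that is radial whenever it is within $2t$ of the boundary.

\begin{lemma}\label{lem:tube}
Take at most three disjoint tubes of width $t$. Give each a colour to which the boundary is favourable at both of its extremities. If the images of the cells are small enough in terms of $t$, then with probability at least $c(t)$ every tube contains a $\xi$-path of its colour joining its two extremities.
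\end{lemma}

\begin{proof}
Condition on everything outside one plus tube. At each extremity, Proposition~\ref{prop:cross} gives a crosscut in a small half-annulus with probability at least $1/2$. Cover the curve between the two inner half-circles by a bounded number of much smaller discs. By Koebe's theorem and Lemma~\ref{lem:mix}(b), each disc is surrounded by a $\xi^+$-circuit in the tube with probability at least $c$. The outer boundary of the union of the filled circuits is connected in $\xi^+$ and meets both crosscuts. Apply positive association, and then treat the other tubes in turn.
\end{proof}

\begin{lemma}\label{lem:count}
Let $N_\rho$ be the maximal number of non-overlapping arcs of diameter at least $\rho$ in the loops of $\Gamma^\delta$. It has exponential tails, uniformly in small $\delta$. The same holds, uniformly over states, for the number of interface crossings of an unrevealed annulus of large aspect ratio. In particular, $\Gamma^\delta$ is tight.
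\end{lemma}

\begin{proof}
The conformal maps from $\Ub$ to the discrete domains converge uniformly, by Rad\'o's theorem. It is thus enough to count crossings of finitely many annuli, and of half-annuli centred on $\partial\Ub$, all of large aspect ratio.

In such a region, reveal in cyclic order the minus clusters of the region that touch its inner boundary. Once a crossing cluster has been found, the remaining ones lie in a conformal rectangle of large extremal length whose lateral sides are favourable to $+$. By Proposition~\ref{prop:cross}, another one exists with conditional probability at most $1/2$. Each crossing cluster borders at most two crossings by loops. Loops that follow a free boundary around a plus cluster are handled by colour symmetry. Finally, bounds on $N_\rho$ for all $\rho$ give precompactness \cite{AB}.
\end{proof}

\subsection{The mean height near an interface}

Reveal an initial and a final part of $\gamma^\delta$, or all of $\gamma^\delta$, or the first $n$ generations of loops. Let $O$ be a complementary component, taken inside a loop of generation $n$ in the last case. No edge across $\partial O$ carries an interaction, so the model in $O$ is independent of the rest. Moreover, $\partial O$ lies in a single cluster $\Cc$ of the current. Write $k=h(\Cc)$ and $\epsilon=\epsilon_\Cc$.

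For a site $w\in O$, let $X(w)$ be the colour of the outermost $\xi$-cluster in $O$ that contains or surrounds $w$. This is the spin along the boundary of the hole of $\Cc$ containing $w$. Define
\[
m(w)=\Eb[X(w)\mid\text{state}]\in[-1,1].
\]
By Theorem~\ref{thm:DLQ}(a), $h(w)-k-\epsilon X(w)$ is a sum of terms $\pm2\epsilon_{\Cc'}$. There is one term for each other cluster $\Cc'$ in $O$ that is \emph{odd around} $w$, meaning that an odd number of its loops surround $w$. Averaging over these signs only, we get
\begin{equation}\label{eq:mean}
\Eb[h(w)\mid\tau,\xi,k,\epsilon]=k+\epsilon X(w),\qquad
|\mathrm{Cov}(h(w),h(w')\mid\tau,\xi,k,\epsilon)|\le4\mathsf R(w,w'),
\end{equation}
where $\mathsf R(w,w')$ counts the clusters $\Cc'$ that are odd around both points. These clusters are nested, and all but the innermost contain a loop around both points. Hence $\mathsf R(w,w')\le1+N_{|w-w'|}$.

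If a $\xi$-circuit in $O$ surrounds $w$ and $w'$, then $X(w)=X(w')$. By Lemma~\ref{lem:mix}(b), the functions $m$ are therefore asymptotically equicontinuous away from $\partial O$.

\begin{lemma}[Locality]\label{lem:loc}
Let $U\subset O$ be bounded by a crosscut of $O$ and an arc of $\partial O$ favourable to one colour. Let $\eta$ be the harmonic measure in $U$ of the crosscut, seen from a site $w$. There is a number $m_U(w)$, depending only on $U$, $w$, the colour and the spins revealed in $U$, such that
\[
\big|\Eb[X(w)\mid\text{state, and }(\tau,\xi)\text{ outside }U]-m_U(w)\big|\le C\eta^\alpha.
\]
If all of $\partial O$ is favourable to one colour, then, given the state,
\begin{equation}\label{eq:decor}
|\mathrm{Cov}(X(w),X(w'))|+\Pb[\mathsf R(w,w')>0]\le Ce^{-\alpha d_O(w,w')}.
\end{equation}
\end{lemma}

\begin{proof}
Say that the colour is $+$. Define $X_U(w)$ like $X(w)$, using only the configuration in $U$. It is increasing in $(\tau,\xi^+,-\xi^-)$. Let $m_U(w)$ be its mean when the crosscut bounding $U$ is wired $+$.

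By Proposition~\ref{prop:cross}, with probability at least $1-C\eta^\alpha$ there is a $\xi^+$-crosscut separating $w$ from the crosscut bounding $U$. On this event $X(w)=X_U(w)$, and this value is determined on the side of the $\xi^+$-crosscut that contains $w$. Lemma~\ref{lem:mono} bounds the conditional mean of $X_U(w)$ above by $m_U(w)$. For the lower bound, condition on the outermost such $\xi^+$-crosscut. The law on the side of $w$ is the wired law in $U$ conditioned on this path being open in $\xi^+$. Under that law, the mean of $X_U(w)$ is at least $m_U(w)$ by positive association.

For \eqref{eq:decor}, choose disjoint $U\ni w$ and $U'\ni w'$, both with $\eta\le Ce^{-cd_O(w,w')}$. Replace $X(w')$ by $X_{U'}(w')$ and use the first statement. A $\xi$-crosscut between $w$ and $w'$ also forces $\mathsf R(w,w')=0$.
\end{proof}

\section{Local sets from discrete explorations}\label{sec:local}

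\subsection{Harmonicity of conditional means}

Approximate harmonicity of the mean height is proved for the six-vertex model in \cite{ADHLM1}. At the Ising point, the form that we need has a short proof. It rests on Smirnov's identity for the Laplacian of the primitive of a squared fermion \cite{Smi}.

\begin{lemma}\label{lem:harm}
Let $B$ be a disc with $\overline B\subset D$, and let $f\in C_c^\infty(B)$. Then
\[
\Eb\big|\Eb[(h^\delta,\Delta f)\mid h^\delta\text{ outside }B]\big|\longrightarrow0,
\]
where the pairing uses the values of $h^\delta$ on the vertices of $D^\delta$.
\end{lemma}

\begin{proof}
Take a smaller disc $B'$ containing the support of $f$. We may condition on more, namely on all dimers not contained in $B'$. Let $K'$ be the restriction of $K$ to the vertices left uncovered, and set $R=K'^{-1}-K^{-1}$. At a corner $c=(v,u)$ inside $B'$, the conditional mean of $h(u)-h(v)$ is $\pm2R(w_c,b_c)$, with a sign independent of $c$.

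\emph{Size of $R$.} Let $\mathcal D$ be the dimer partition function, and $\mathcal D(w,b)$ the one with $w$ and $b$ removed. Expanding cofactors and summing over the conditioning gives $\Eb|R(w,b)|\le2\mathcal D(w,b)/\mathcal D$. We claim that, for corners $c=(v,u)$ and $c'=(v',u')$,
\begin{equation}\label{eq:monomer}
\mathcal D(w_c,b_{c'})/\mathcal D\le\langle\sigma_v\sigma_{v'}\rangle .
\end{equation}
Call a vertex of a quadrangle \emph{used} if it is removed or covered by a road. A quadrangle has weight $1$ if none or all of its vertices are used, weight $1/\sqrt2$ if exactly two adjacent ones are used, and weight $0$ otherwise. In the second case, mark the primal or dual edge that separates the used vertices from the others.

The marks form non-crossing primal and dual subgraphs, with weight $1/\sqrt2$ per edge. Without removed vertices, every non-crossing pair of even subgraphs arises from exactly two road configurations. With removed vertices, the subgraphs have sources $\{v,v'\}$ and $\{u,u'\}$, and each pair arises at most twice. Fix the primal subgraph. Dropping the dual sources increases the sum, because Ising correlations are at most $1$. The dual subgraph is then the set of domain walls of some $\tau$. Since $\tanh2\beta=1/\cosh2\beta=1/\sqrt2$, the primal sum is the high-temperature expansion of $\sigma$ given $\tau$. This proves \eqref{eq:monomer}.

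Critical correlations tend to $0$ with the distance. So the average of $\Eb|R|$ over pairs of points in a compact subset of $B'$ tends to $0$.

\emph{The Laplacian.} Away from $\partial B'$, the function $F(c)=R(w_c,b)$ satisfies
\begin{equation}\label{eq:prop}
F(c)=\omega F(c')+\bar\omega F(c'').
\end{equation}
Here $c'$ and $c''$ are the corners in the quadrangle of $b_c$ that share with $c$ its vertex and its face, respectively. The matrix $\left(\begin{smallmatrix}\omega&\bar\omega\\ \bar\omega&\omega\end{smallmatrix}\right)$ is symmetric and unitary, so $c\mapsto\overline{R(w,b_c)}$ satisfies \eqref{eq:prop} as well. These are the s-holomorphicity relations. Solving them for the four nearest translates of $c$ shows that the sum of $F$ over these translates is $4F(c)$. Thus $F$ is discrete harmonic on each translation class of corners.

List the corners at $v$ as $c_0,\dots,c_3$, with $c_{j+1}=c_j'$, and put $d_j=c_j''$. The corner $d_j$ lies at a neighbour of $v$ and is a translate of $c_{j-1}$. Put $x_j=F(c_j)$ and
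\[
(Px)_j=x_j-\omega x_{j+1}-\bar\omega x_{j-1}=\bar\omega\,\big(F(d_j)-F(c_{j-1})\big).
\]
The matrix $P$ is Hermitian and $P^2=2P$. Therefore
\[
\sum_j\big(|F(c_j)|^2-|F(d_j)|^2\big)=-2\langle x,Px\rangle=-\|Px\|^2=-\tfrac12\sum_j|F(d_j)-F(c_{j-1})|^2 .
\]
Polarise this identity and apply it to $R$. Since $c_j$ and $d_j$ share a face, the left side becomes a fixed multiple of the discrete Laplacian at $v$ of the conditional mean of $h$. The right side becomes a sum of mixed second differences of $R$, with one difference in each variable.

By the gradient estimate for discrete harmonic functions, these differences are at most $C\delta^2$ times the average of $|R|$. So the Laplacian is $o(\delta^2)$ in $L^1$, uniformly on the support of $f$. Summation by parts concludes the proof.
\end{proof}

In particular, every subsequential limit $\mf$ of the functions $m$ is harmonic. Indeed, if $B$ is at positive distance from the revealed curves, then these curves, $k$ and $\epsilon$ are determined by $h$ outside $B$. We can then apply \eqref{eq:mean} and Theorem~\ref{thm:DLQ}(b).

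\subsection{The conditional law of the limiting field}

Let $A^\delta$ be either $\gamma^\delta$ together with the boundary, or the complement of the interiors of the loops of generation $n$. Let $Y^\delta$ record $A^\delta$, the revealed curves, their values of $k$ and $\epsilon$, and the functions $m$.

\begin{proposition}\label{prop:local}
Let $(\varphi,Y)$ be a subsequential limit of $(ah^\delta,Y^\delta)$, and let $A$ be the Hausdorff limit of $A^\delta$. Then $A$ is a thin local set. Given $Y$, the field $\varphi$ is the sum of a GFF in $D\setminus A$ and the function $\psi=a(k+\epsilon\mf)$.
\end{proposition}

\begin{proof}
\emph{Locality.} Let $U$ be open with $\overline U\subset D$. Let $F$ be a bounded continuous function of $Y$ that vanishes unless $\dist(A,U)>\ep$. Then $F(Y^\delta)$ is determined by $h^\delta$ outside $U$. Let $B\subset U$ be a disc, let $f\in C_c^\infty(B)$, and let $g_1,\dots,g_j$ be test functions supported off $\overline B$. Lemma~\ref{lem:harm} and the convergence of moments give
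\[
\Eb\big[F(Y)\,(\varphi,\Delta f)\,(\varphi,g_1)\cdots(\varphi,g_j)\big]=0 .
\]
The variable $(\varphi,\Delta f)$ is uncorrelated with each $(\varphi,g_i)$, so the same holds for the Wick product.

Let $\kappa\in H_0^1(D)^{\otimes(j+1)}$ be the kernel of order $j+1$ in the Wiener chaos expansion of $\Eb[F(Y)\mid\varphi]$. We have shown that for almost every $(x_1,\dots,x_j)$, the function $\kappa(\cdot,x_1,\dots,x_j)$ is harmonic in $U\setminus\{x_1,\dots,x_j\}$. It has finite Dirichlet energy, so it is harmonic in $U$. By symmetry, this holds in each variable. Hence $\Eb[F(Y)\mid\varphi]$ does not depend on the zero-boundary part of $\varphi$ in $U$. By (C1), $\varphi=\hf+\varphi^A$, where $\varphi^A$ is a GFF in $D\setminus A$ given $(Y,\hf)$.

\emph{The harmonic function.} Let $u,u'$ lie in one component $O$ of $D\setminus A$, with $|u-u'|\ge\rho$. By \eqref{eq:mean}, \eqref{eq:decor} and the Cauchy--Schwarz inequality, the covariance of $h^\delta(u)$ and $h^\delta(u')$ given $Y^\delta$ is at most
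\[
Ce^{-\alpha d_{O^\delta}(u,u')}\big(1+\Eb[N_{\rho/2}^2\mid Y^\delta]^{1/2}\big),
\]
where $O^\delta$ is the corresponding discrete component. The last factor is bounded in $L^2$ by Lemma~\ref{lem:count}. Integrating against test functions and passing to the limit, we find an almost surely finite $C_\rho(Y)$ such that
\[
\Eb[(\hf-\psi)(u)(\hf-\psi)(u')\mid Y]+G_O(u,u')\le C_\rho(Y)e^{-\alpha d_O(u,u')}.
\]
The first term is harmonic in $u'\in O$, and its upper limit at $\partial O$ is at most $0$. By the maximum principle it is at most $0$ at $u'=u$. Thus $\hf=\psi$ off $A$.

\emph{Thinness.} A disc surrounded by $2n$ disjoint $\xi$-circuits of alternating colours does not meet $A^\delta$. For $\gamma^\delta$, one circuit is enough. Lemma~\ref{lem:mix}(b) thus gives $\Pb[\dist(z,A)<\ep]\le C\ep^\alpha$, locally uniformly in $z\in D$. So $A$ has upper Minkowski dimension less than $2$ on compact sets, and (C2) applies.
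\end{proof}

\section{The height gap (proof of Theorem~\ref{thm:chordal})}\label{sec:gap}

In this section the spins have free boundary conditions, so that $k=0$ and $\epsilon=1$ along $\gamma^\delta$. If we trace parts of $\gamma^\delta$ from its two extremities, the remaining domain has one boundary arc favourable to $+$ and one favourable to $-$. A rectangle as in (C3) has both lateral sides on the same arc. After the usual rounding of the curve at the lattice scale, Proposition~\ref{prop:cross} therefore verifies the hypothesis of (C3).

We pass to a subsequence along which the field, the curve, its driving function, and the function $m$ for the fully revealed curve converge jointly. Proposition~\ref{prop:cross} also shows that the limit $\gamma$ almost surely avoids any given point of $\partial D\setminus\{x,y\}$. So $\gamma\cap\partial D$ has zero harmonic measure. For $z\in D$, let $O(z)$ be its component in $D\setminus\gamma$. Let $\varsigma(z)=+1$ if $z$ is on the left of $\gamma$, and $\varsigma(z)=-1$ otherwise.

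\subsection{The effective height is deterministic}

\begin{proposition}\label{prop:gap}
There is a deterministic $b\ge0$ such that, almost surely,
\[
\mf(z)=b\,\varsigma(z)\hmeas_{O(z)}(z,\gamma)\qquad\text{for all }z\in D\setminus\gamma.
\]
\end{proposition}

\begin{proof}
When nothing is revealed, $m=0$ by symmetry. By Lemma~\ref{lem:loc}, $\mf$ therefore vanishes on $\partial D\setminus\gamma$. Lemma~\ref{lem:mono} gives $\varsigma\mf\ge0$. It remains to find $b$ such that $\mf$ tends to $\varsigma(z)b$ along a Brownian motion from $z$, on the event that it leaves $O(z)$ at a point of $D$.

Fix $z$ and $\rho>0$. We use two small parameters $\eta$ and $r$, and take the limits in the order $\delta\to0$, $r\to0$, $\eta\to0$. Below, $O$ is the discrete component of $z$. The letter $w$ ranges over the sites nearest to the points of $\frac r{10}\Zb^2$ that are at distance at least $\rho$ from $z$ and from $\partial D$.

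\smallskip
\emph{Step 1: few points see an oscillation.} For every $K\ge1$,
\begin{equation}\label{eq:mass}
\sum_wG_O(z,w)\,\mathbf 1\{r/K\le\dist(w,\partial O)\le3r\}\le C(K).
\end{equation}
Indeed, by Harnack's inequality the sum is at most $C(K)r^{-2}$ times the expected time that Brownian motion spends within $3r$ of $\partial O$ before leaving $O$. As $O$ is simply connected, this time is at most $Cr^2$.

Call $w\in O$ \emph{$(K,\theta)$-rough} if it contributes to \eqref{eq:mass} and $m$ oscillates by at least $\theta$ on the hyperbolic ball of radius $K$ around $w$. We claim that
\begin{equation}\label{eq:rough}
\lim_{r\to0}\limsup_{\delta\to0}\ \Eb\sum_wG_O(z,w)\,\mathbf 1\{w\text{ is }(K,\theta)\text{-rough}\}=0 .
\end{equation}
In the limit $\delta\to0$, a rough point has $\int|\nabla\mf|^2\ge c(K,\theta)$ on its hyperbolic ball of radius $K+1$. These balls have bounded overlap and lie within $C(K)r$ of the boundary. By Harnack's inequality, the upper limit of the sum is at most
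\[
C(K,\theta)\int_{\dist(u,\partial O(z))\le C(K)r}G_{O(z)}(z,u)\,|\nabla\mf(u)|^2\,du .
\]
The integral over all of $O(z)$ is finite, since $\mf$ is bounded and harmonic. So the bound tends to $0$ with $r$, and \eqref{eq:mass} allows us to take expectations.

\smallskip
\emph{Step 2: exploration from both ends.} For each $w$, trace $\gamma^\delta$ from $x$ until it reaches $B(w,2r)$, and backwards from $y$ until it reaches $B(w,2r)$. Call $w$ \emph{active} if the curve does reach this disc, and some path from $z$ to $w$ stays at distance at least $r/2$ from the traced parts and from the boundary.

For active $w$, let $\Omega_w$ be the remaining component containing $w$, and let $\gamma'$ be the untraced part of the curve. Let $\Phi:\Omega_w\to\Ub$ be conformal, with $\Phi(w)=0$ and $\Phi(z)>0$. By the Beurling estimate, $\Phi(z)\to1$ uniformly as $r\to0$. Also $G_{\Omega_w}(z,w)\asymp1-\Phi(z)$.

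The images of the two tips are at distance at least an absolute constant $c_0$ from $1$. To see this, suppose that one of them is very close to $1$. Apply the length--area inequality to circles around it, with the spherical metric in the variable $(u-w)/r$. This gives a crosscut of $\Omega_w$ of very small spherical length that separates $w$ from both $z$ and that tip. The crosscut meets the segment from $w$ to the tip, so its Euclidean diameter is less than $r/2$. The path from $z$ to $w$ must cross it, which is a contradiction.

Let $\varsigma_w$ be the colour of the boundary arc whose image contains $1$. Call the other arc the \emph{opposite arc}, and call it \emph{short} if its image has length less than $\eta$. Let $H_w$ be the event that $\Phi(\gamma')$ avoids $B(1,2\eta)$. On $H_w$, the point $z$ is on the side of colour $\varsigma_w$. Given the traced parts, Proposition~\ref{prop:cross} yields
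\begin{equation}\label{eq:H}
\Pb[H_w^c]\le C\eta^\alpha,
\end{equation}
and, if the opposite arc is short,
\begin{equation}\label{eq:short}
\Pb[\Phi(\gamma')\text{ leaves the $\sqrt\eta$-neighbourhood of the image of that arc}]\le C\eta^\alpha.
\end{equation}
Set $w^*=\Phi^{-1}(1-\eta^2)$ and $M_w=m_U(w^*)$, where $U=\Phi^{-1}(B(1,\eta))$. The number $M_w$ is determined by the traced parts. By Lemma~\ref{lem:loc},
\begin{equation}\label{eq:M}
|m(w^*)-M_w|\le\theta\quad\text{on }H_w,\qquad\text{where }\theta=C\eta^\alpha .
\end{equation}

\smallskip
\emph{Step 3: reference pieces.} Let $S$ be a lattice square of side $r/2$ centred at $w+r$, up to rounding. For a colour $\varsigma$, let $\mathcal P_\varsigma$ be the set of pieces that cross $S$ between its two vertical sides and have colour $\varsigma$ above them. Give $\pi$ the weight $\nu(\pi)$, the probability of $E_\pi$ in the full plane. The total weight is at least $c$. Indeed, chains of circuits as in Lemma~\ref{lem:tube} produce crossings of opposite colours in the top and bottom thirds of $S$.

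Uniformise the unbounded component of the complement of $\pi$ by the exterior of $\Ub$. Both sides of $\pi$ become arcs of length at least $c$. In these coordinates, let $U_\pi$ be a half-disc of small fixed radius at the midpoint of the upper side, and let $w_\pi$ be the point at distance $\eta$ above that midpoint. After adjusting the constants in $\theta$, Lemma~\ref{lem:loc} gives
\begin{equation}\label{eq:pi}
|m(w_\pi)-m_{U_\pi}(w_\pi)|\le\theta
\end{equation}
whenever $\gamma^\delta$ contains $\pi$ and the rest of $\gamma^\delta$ stays away from $U_\pi$.

Let $b=b(\delta,r,\eta)$ be a median of $\varsigma\,m_{U_\pi}(w_\pi)$ under the normalised weight $\nu$ on $\mathcal P_\varsigma$. By translation invariance and colour symmetry, it depends on neither $w$ nor $\varsigma$.

\smallskip
\emph{Step 4: inserting a piece.} Suppose that $w$ is active and that its opposite arc is not short. Let $\mathcal P\subset\mathcal P_{\varsigma_w}$ carry at least half of the weight. We claim that there is $K=K(\eta)$ such that, with conditional probability at least $c(\eta)$, all of the following hold for some $\pi\in\mathcal P$:
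\begin{equation}\label{eq:insert}
\begin{gathered}
H_w\text{ and }\eqref{eq:pi};\qquad \dist(w,\partial O)\ge r/K;\\
d_O(w,w^*),\ d_O(w,w_\pi)\le K;\qquad G_O(z,w)\ge G_{\Omega_w}(z,w)/K .
\end{gathered}
\end{equation}
By Lemma~\ref{lem:mix}(a), the event $E_\pi$ has conditional probability at least $c\nu(\pi)$. Given $E_\pi$, map the doubly connected component of $\Omega_w\setminus\pi$ to a round annulus. Its modulus is bounded above and below. By Schwarz reflection, the changes of coordinates near its two boundary circles have bounded distortion.

In this annulus, choose a corridor $T$ from $\Phi^{-1}(1)$ through $w$ to the upper side of $\pi$, containing $\Phi^{-1}(B(1,c_0/4))$ and a neighbourhood of $U_\pi$. Choose two tubes of colour $\varsigma_w$, one on each side of $T$, from the arc of that colour to the upper side of $\pi$. Choose a third tube, of the other colour, from the opposite arc to the lower side of $\pi$. The corridor and the tubes can be taken disjoint and of width $c(\eta)$. By Lemma~\ref{lem:tube}, all three tubes are crossed with probability at least $c(\eta)$.

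On that event, each side of $\pi$ is connected to the boundary arc of its colour, so $\pi\subset\gamma'$. The first two tubes keep $\gamma'$ out of $T$, so $T\subset O$. This gives \eqref{eq:insert}. For the last inequality we use the boundary Harnack principle: a positive harmonic function on $\Ub\cap B(1,t)$ that vanishes on $\partial\Ub$ is comparable to a multiple of $1-|u|$ on $\Ub\cap B(1,t/2)$.

The expected number of successful $\pi\in\mathcal P$ is thus at least $c(\eta)$. This number is at most the number of interface crossings of $S$, whose second moment is bounded by Lemma~\ref{lem:count}. The claim follows.

\smallskip
\emph{Step 5: $M_w$ is close to the median.} For events $F_w$, write
\[
\mathbf M[F_w]=\sum_w\Eb\big[G_{\Omega_w}(z,w)\,\mathbf 1\{w\text{ is active}\}\,\mathbf 1_{F_w}\big].
\]
The total mass of $\mathbf M$ is bounded independently of $\eta$ and $r$. To see this, apply \eqref{eq:short} or Step~4 with a fixed small $\eta_0$ in place of $\eta$. In both cases, with conditional probability at least $c$ we have $\dist(w,\partial O)\ge cr$ and $G_O(z,w)\ge cG_{\Omega_w}(z,w)$. Then use \eqref{eq:mass}.

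Let $F_w$ be the event that the opposite arc is not short and $|\varsigma_wM_w-b|>3\theta$. It is determined by the traced parts. On $F_w$, apply Step~4 to the pieces whose value lies at the median or on the other side of it from $\varsigma_wM_w$. By \eqref{eq:M} and \eqref{eq:pi}, the event \eqref{eq:insert} then implies $|m(w^*)-m(w_\pi)|\ge\theta$. Consequently,
\begin{equation}\label{eq:key}
\mathbf M[F_w]\le C(\eta)\,\Eb\sum_wG_O(z,w)\,\mathbf 1\{w\text{ is }(K,\theta)\text{-rough}\}.
\end{equation}
By \eqref{eq:rough}, this tends to $0$ as $\delta\to0$ and then $r\to0$.

\smallskip
\emph{Step 6: conclusion.} Run an independent Brownian motion from $z$ until it is at distance $r$ from $\partial O$, and call the endpoint $W_r$. Suppose that $W_r$ is at distance more than $2\rho$ from $z$ and $\partial D$, and select the nearest point $w$. This point is active, and $\gamma'$ meets $B(w,1.1r)$. Given the curve, a point $w$ is selected with probability at most $CG_O(z,w)\le CG_{\Omega_w}(z,w)$. We exclude five events for the selected point.
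\begin{itemize}
\item The opposite arc is short. By the Schwarz lemma, $\Phi(\gamma')$ meets $B(0,0.6)$. By \eqref{eq:short} and the bound on the mass of $\mathbf M$, this event has probability at most $C\eta^\alpha$.
\item The event $H_w$ fails. By \eqref{eq:H}, this also has probability at most $C\eta^\alpha$.
\item The event $F_w$ holds. By \eqref{eq:key}, its probability tends to $0$.
\item The event $H_w$ holds and $d_O(w,w^*)>K'$. The boundary Harnack principle gives $G_O(z,w)\le C\eta^{-2}G_O(w^*,w)\,G_{\Omega_w}(z,w)$. For $K'=K'(\eta)$ large, this event thus has probability at most $\eta$.
\item The point $w$ is $(K',\theta)$-rough. By \eqref{eq:rough}, the probability of this tends to $0$.
\end{itemize}
Outside these events, $z$ lies on the side of colour $\varsigma_w$ and
\[
|m(W_r)-\varsigma_wb|\le|m(W_r)-m(w^*)|+|m(w^*)-M_w|+|M_w-\varsigma_wb|\le5\theta .
\]
Let $\delta$, $r$ and $\eta$ tend to $0$ in this order, along sequences for which $b(\delta,r,\eta)$ converges at each stage. The limit $b$ depends on neither $z$ nor $\rho$, and $\mf(W_r)$ converges almost surely as $r\to0$. Letting $\rho\to0$ finishes the proof.
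\end{proof}

\subsection{Identification of the chordal limit}

\begin{proof}[Proof of Theorem~\ref{thm:chordal}]
The conditional mean $m_t(z)$ of $h(z)$, given the curve up to capacity time $t$, is a bounded martingale. Let $\mf_t$ be a joint subsequential limit. It is bounded and harmonic off $\gamma[0,t]$.

A Brownian motion from $z$ leaves its component of $D\setminus\gamma[0,t]$ at a prime end other than the tip and the target. By Proposition~\ref{prop:cross}, the rest of the discrete curve enters a conformal $\eta$-neighbourhood of this prime end with a probability that tends to $0$ with $\eta$. Lemma~\ref{lem:loc} then shows that $\mf_t-\mf$ tends to $0$ along the Brownian path. By Proposition~\ref{prop:gap}, $\mf_t=bg_t$, with $g_t$ as in (C4). Hence $bg_t(z)$ is a martingale.

By Proposition~\ref{prop:local}, for almost all $z,z'$,
\begin{equation}\label{eq:green}
G_D(z,z')=a^2b^2\,\Eb[g_\infty(z)g_\infty(z')]+\Eb[G_{D\setminus\gamma}(z,z')].
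\end{equation}
If $b=0$, this forces $\gamma\subset\partial D$, which is impossible. So $b>0$, and $\gamma$ is an $\mathrm{SLE}_4(-1;-1)$ by (C4). The level line has the same law and satisfies \eqref{eq:green} with $\lambda$ in place of $ab$. Thus
\[
b=\lambda/a=1/\sqrt2 .
\]
Proposition~\ref{prop:local} now shows that $(\varphi,\gamma)$ is the level line coupling. This identifies every subsequential limit.
\end{proof}

\section{Scaling limit of the odd part}\label{sec:loops}

\subsection{First properties of limiting loops}

By Lemma~\ref{lem:count}, we may pass to a subsequence along which the field, the loops with their labels, and the functions $m$ of all generations converge jointly. For free spins we include the chordal interfaces between a countable dense set of boundary points. A loop of diameter at least $\rho$ has generation at most $N_\rho$, so every limiting loop has a finite generation.

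\begin{lemma}\label{lem:contact}
For plus spins, no limiting loop meets $\partial D$. For free spins, a limiting loop that meets $\partial D$ comes from a spin cluster that touches the discrete boundary, and its contacts have at least three distinct limit points.
\end{lemma}

\begin{proof}
For plus spins, Proposition~\ref{prop:cross} shows that any given boundary point is almost surely avoided. So no limiting loop is contained in $\partial D$. Every loop lies in a cluster of the free current, and Theorem~\ref{thm:DLQ}(c) gives the claim.

For free spins, work in conformal coordinates. Fix a half-disc $V$ centred on the boundary, and let $V_\ep$ be the $\ep$-neighbourhood of the middle half of its boundary arc. Discover from left to right the minus clusters of $V\setminus V_\ep$ that join the half-circle to $V_\ep$. Their number is tight, uniformly in $\ep$, by Lemma~\ref{lem:count}.

For each of them, first reveal its leftmost path to $V_\ep$. Nothing is then revealed to the right of this path. Circles around the boundary point nearest to its end cut the region on its right into rectangles. Their lateral sides lie on the path and on the free boundary, and are favourable to $-$. Take three such rectangles, in separated ranges of radii, with extremal lengths of order $\log(1/\ep)$. By Proposition~\ref{prop:cross}, all three have $\xi^-$-crosscuts with probability tending to $1$ as $\ep\to0$. This gives three contacts at mutual distances at least $\ep$. We conclude by using countably many $V$, and colour symmetry.
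\end{proof}

We now compare arbitrary pieces with pieces of the chordal interface. Decorate a piece $\pi$ with the numbers $m_U(u)$, where $U$ ranges over the half-discs on either side of $\pi$ and $u\in U$. We take $U$ and $u$ with rational parameters in the exterior conformal coordinates of $\pi$, so the decoration lies in a compact metric space. Call a limit of decorated pieces \emph{regular} if the curve is simple and, on its side of colour $\varsigma$, the value $m_U(u)$ tends to $\varsigma/\sqrt2$ as $u$ tends to an interior point of the arc of $U$.

By Section~\ref{sec:gap}, the limit $\gamma$ is simple and $\mf$ has boundary values $\pm1/\sqrt2$ on $\gamma\cap D$. Together with Lemma~\ref{lem:loc}, this shows that all non-trivial limits of pieces of $\gamma^\delta$ in compact subsets of $D$ are regular.

An \emph{excursion} in a disc $B$ is a piece of an interface that runs inside $B$ from $\partial B$ to $\partial B$.

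\begin{lemma}\label{lem:transfer}
Fix a disc $B$. Almost surely, every limit of excursions in $B$ that is contained in $D$ and has distinct endpoints is regular. This holds for both boundary conditions.
\end{lemma}

\begin{proof}
Consider the possible excursions $\pi$ in a fixed compact subset of $D$, with endpoints at distance at least $\ep$. Each side of $\pi$ has harmonic measure at least $c(\ep)$ from infinity, since a Brownian motion can cross $B$ from either arc of $\partial B$ to the other. For free spins, given $E_\pi$, Lemma~\ref{lem:tube} connects each side of $\pi$ to the boundary arc of its colour with probability at least $c$. Hence
\[
\Pb[E_\pi]\le C\,\Pb^{\mathrm{free}}[\pi\subset\gamma^\delta].
\]
By Lemma~\ref{lem:mix}(a), this also holds with plus spins on the left side, after shifting the lattice.

The two sides define measures on decorated excursions. By Lemma~\ref{lem:count}, they are tight and the numbers of excursions are uniformly integrable. Every limit of the measures on the right is carried by regular pieces. The same is therefore true on the left.
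\end{proof}

\begin{proposition}\label{prop:simple}
Almost surely, every limiting loop is simple. Inside it, the function $\mf$ of its generation is the constant $\varsigma/\sqrt2$, where $\varsigma$ is the colour of its spin cluster.
\end{proposition}

\begin{proof}
We first treat a limiting loop $\ell$ contained in $D$. All discs below have rational centre and radius.

\emph{Excursions have distinct endpoints.} Let $\pi$ be an excursion in $B$ of diameter larger than $\rho$, at distance more than $\rho$ from $\partial D$, with endpoints at distance at most $\ep$. Close it up by a short arc just outside $B$. Draw the circles of radii $2\ep$ and $\rho/2$ around one endpoint. On each of them, take the component of the complement of $\pi$ that contains the part outside $B$.

These two arcs are the ends of a conformal rectangle in $D$, of extremal length at least $c\log(\rho/4\ep)$. Its lateral sides both lie on the outer side of $\pi$, and it separates the endpoints of $\pi$ from the points at distance $\rho$ from $B$. By Proposition~\ref{prop:cross}, given $E_\pi$, the loop reaches distance $\rho$ from $B$ with probability at most $C(\ep/\rho)^\alpha$. By Lemma~\ref{lem:count}, $\sum_\pi\Pb[E_\pi]\le C(\rho)$. We conclude that if $\ell\not\subset\overline B$, then its non-trivial limiting excursions in $B$ have distinct endpoints. They are regular by Lemma~\ref{lem:transfer}.

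\emph{One extreme point is visited only once.} Let $e^\delta$ be the point of the discrete loop farthest from the origin, with a fixed rule for ties. Along a further subsequence, $e^\delta\to e$. Take a small disc $B\ni e$, and let $\pi$ be the excursion in $B$ through $e^\delta$. The point $e^\delta$ is a function of $\pi$, and the limit of $\pi$ is simple. So on each side of $\pi$, the disc $B(e^\delta,\ep)$ is separated from $\partial B$ by a rectangle with lateral sides on that side of $\pi$. Its extremal length tends to infinity as $\delta\to0$ and then $\ep\to0$. Apply Proposition~\ref{prop:cross} given $E_\pi$, and sum over $\pi$. In the limit, no other excursion passes through $e$. Hence $\ell$ visits $e$ only once.

\emph{The loop is simple.} Suppose that a double point splits $\ell$ into two non-trivial closed curves $\ell_1$ and $\ell_2$. The point $e$ lies on only one of them, say $\ell_2$. It is an extreme point of the convex hull of $\ell$, so it is outside the convex hull of $\ell_1$. Some disc $B$ therefore contains $\ell_1$ and has $e\notin\overline B$. Then $\ell_1$ is part of a regular excursion, which is a contradiction.

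Every point of $\ell$ is interior to a regular excursion in a small disc. Since $\ell$ is simple, Lemma~\ref{lem:loc} shows that $\mf$ tends to $\varsigma/\sqrt2$ at that point. So $\mf$ is constant.

\emph{Loops meeting the boundary.} By Lemma~\ref{lem:contact}, the spins are free and the spin cluster has three distinct limiting contacts. Say that it is a minus cluster. Choose disjoint boundary arcs $I_1,I_2,I_3$ around these contacts, with endpoints in the countable dense set.

Consider the chordal interface whose minus arc is $I_j$. The cluster touches both $I_j$ and its complement. So this interface contains the whole outer boundary of the cluster, except for the portion between its two extreme contacts with $I_j$. The three omitted portions are disjoint. Any two points of the parametrising circle of $\ell$ therefore lie in the interior of a common sub-path of a chordal limit, which is simple. So $\ell$ is simple. As before, $\mf$ tends to $\varsigma/\sqrt2$ on $\ell\cap D$. The set $\ell\cap\partial D$ has zero harmonic measure, and so $\mf$ is again constant.
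\end{proof}

\subsection{Identification of limits}

\begin{proof}[Proof of Theorems~\ref{thm:plus} and~\ref{thm:free}]
Let $A_n$ be the complement in $\overline D$ of the interiors of the limiting loops of generation $n$. These loops are simple, so $A_n$ is the Hausdorff limit of its discrete counterpart. It is connected and contains $\partial D$.

For a loop with inner colour $\varsigma$, Theorem~\ref{thm:DLQ}(a) gives $s=\epsilon\varsigma$. By Propositions~\ref{prop:local} and~\ref{prop:simple}, $A_n$ is a thin local set. Given the first $n$ generations and their labels, the field inside a loop $\ell$ of generation $n$ is an independent zero-boundary GFF $\varphi^\ell$ plus the constant
\begin{equation}\label{eq:label}
a\big(k(\ell)+s(\ell)/\sqrt2\big)=ak(\ell)+\lambda s(\ell).
\end{equation}

For plus spins, the outer spin cluster has height $0$. A loop of the first generation thus has $k=s$, and \eqref{eq:label} equals $(a+\lambda)s=(1+\sqrt2)\lambda s$. For free spins, a loop of the first generation lies in the boundary cluster of the current. So $k=0$, and \eqref{eq:label} equals $\lambda s$. In both cases (C2) identifies $A_1$.

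Now let $\ell$ have labels $(k,s)$, and let $\ell'$ be a loop of the next generation inside it, with labels $(k',s')$. The spin cluster between them has height $k+s=k'-s'$. The difference between the values \eqref{eq:label} of $\ell'$ and $\ell$ is therefore
\[
a(s+s')+\lambda(s'-s)=
\begin{cases}
2\sqrt2\lambda\,s&\text{if }s'=s,\\
-2\lambda\,s&\text{if }s'=-s.
\end{cases}
\]
Compare the conditional laws at generations $n$ and $n+1$. Given the first $n$ generations, the part of $A_{n+1}$ inside $\ell$ is a local set of $\varphi^\ell$ with these two values. It is connected to $\ell$, and it has Minkowski dimension less than $2$ on compact sets. By (C2) it is $\Ab_{-2\lambda,2\sqrt2\lambda}(\varphi^\ell)$ if $s=1$, and $\Ab_{-2\sqrt2\lambda,2\lambda}(\varphi^\ell)$ if $s=-1$.

By induction, every subsequential limit is the stated function of $\varphi$. This proves both theorems.
\end{proof}

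\begin{thebibliography}{99}
\small
\bibitem{AB} M.~Aizenman and A.~Burchard, \emph{H\"older regularity and dimension bounds for random curves}, Duke Math. J. 99 (1999).
\bibitem{AHL} T.~Alcalde L\'opez, L.~Heeney and M.~Lis, \emph{The Ising magnetisation field and the Gaussian free field}, arXiv:2602.05886.
\bibitem{AS} T.~Alcalde L\'opez and A.~Sep\'ulveda, \emph{Excursion decomposition of the XOR-Ising model}, arXiv:2602.06011.
\bibitem{ASW} J.~Aru, A.~Sep\'ulveda and W.~Werner, \emph{On bounded-type thin local sets of the two-dimensional Gaussian free field}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{ADHLM1} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu, \emph{Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.
\bibitem{ADHLM2} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu, \emph{Conformal invariance of the planar four-state Potts model and its random-cluster representation}, arXiv:2610.08507.
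\bibitem{BT} C.~Boutillier and B.~de Tili\`ere, \emph{Height representation of XOR-Ising loops via bipartite dimers}, Electron. J. Probab. 19 (2014).
\bibitem{Che} D.~Chelkak, \emph{Robust discrete complex analysis: a toolbox}, Ann. Probab. 44 (2016).
\bibitem{CDH} D.~Chelkak, H.~Duminil-Copin and C.~Hongler, \emph{Crossing probabilities in topological rectangles for the critical planar FK-Ising model}, Electron. J. Probab. 21 (2016).
\bibitem{Dub} J.~Dub\'edat, \emph{Exact bosonization of the Ising model}, arXiv:1112.4399.
\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers and I.~Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.
\bibitem{DLQ1} H.~Duminil-Copin, M.~Lis and W.~Qian, \emph{Conformal invariance of double random currents I: identification of the limit}, Proc. Lond. Math. Soc. 130 (2025).
\bibitem{DLQ2} H.~Duminil-Copin, M.~Lis and W.~Qian, \emph{Conformal invariance of double random currents II: tightness and properties in the discrete}, arXiv:2107.12880.
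\bibitem{JSW} J.~Junnila, E.~Saksman and C.~Webb, \emph{Imaginary multiplicative chaos: moments, regularity and connections to the Ising model}, Ann. Appl. Probab. 30 (2020).
\bibitem{KS} A.~Kemppainen and S.~Smirnov, \emph{Random curves, scaling limits and Loewner evolutions}, Ann. Probab. 45 (2017).
\bibitem{Mil} J.~Miller, \emph{Universality for SLE(4)}, arXiv:1010.1356.
\bibitem{MS} J.~Miller and S.~Sheffield, \emph{Imaginary geometry I: interacting SLEs}, Probab. Theory Related Fields 164 (2016).
\bibitem{OAI} OpenAI, \emph{The joint scaling limit of critical Ashkin--Teller currents}, preprint, September 2026, github.com/openai/math.
\bibitem{SSV} L.~Schoug, A.~Sep\'ulveda and F.~Viklund, \emph{Dimension of two-valued sets via imaginary chaos}, arXiv:1910.09294.
\bibitem{SS09} O.~Schramm and S.~Sheffield, \emph{Contour lines of the two-dimensional discrete Gaussian free field}, Acta Math. 202 (2009).
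\bibitem{SS13} O.~Schramm and S.~Sheffield, \emph{A contour line of the continuum Gaussian free field}, Probab. Theory Related Fields 157 (2013).
\bibitem{Sep} A.~Sep\'ulveda, \emph{On thin local sets of the Gaussian free field}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).
\bibitem{Smi} S.~Smirnov, \emph{Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model}, Ann. of Math. 172 (2010).
\bibitem{WW} M.~Wang and H.~Wu, \emph{Level lines of Gaussian free field I: zero-boundary GFF}, Stochastic Process. Appl. 127 (2017).
\bibitem{Wil} D.~B.~Wilson, \emph{XOR-Ising loops and the Gaussian free field}, arXiv:1102.3782.
\end{thebibliography}

\end{document}
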